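# A proof of Shermer's conjecture on vertex guards in polygons with holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every polygon with $n$ vertices and $h$ holes can be guarded by $\lfloor (n+h)/3\rfloor$ of its vertices, as conjectured by Shermer in 1982. The bound is best possible. It is derived from a partition of the polygon into convex pieces, each containing a triangle spanned by vertices of the polygon.

## 1. Introduction

Let $P$ be a closed polygonal region with $h$ holes, bounded by $h+1$ disjoint simple polygons with $n$ vertices in total. A point $p$ *sees* $q$ if the segment $pq$ lies in $P$. A *guard set* is a set of vertices of $P$ such that every point of $P$ sees one of them.

**Previous results.**

- For $h=0$, Chvátal [3] proved that there is a guard set of size at most $\lfloor n/3\rfloor$. Fisk [4] gave a proof by 3-colouring.
- O'Rourke proved the bound $\lfloor (n+2h)/3\rfloor$ for all $h$ [10, Ch. 5].
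- Shermer constructed polygons with arbitrarily many holes that need $\lfloor (n+h)/3\rfloor$ guards. He conjectured that this many vertex guards always suffice, and proved it for $h=1$ [10, Ch. 5], [11].
- Hoffmann, Kaufmann and Kriegel [8] and Bjorling-Sachs and Souvaine [2] obtained $\lfloor (n+h)/3\rfloor$ for guards placed *anywhere* in $P$.
- Alipour [1] showed that $\lfloor (n+h)/3\rfloor$ vertex guards can see the vertices and the outer boundary of $P$.

To my knowledge, the conjecture was open for every $h\ge2$, and O'Rourke's bound was the best general bound for vertex guards. We prove the conjecture in a slightly stronger form.

**Theorem 1.** *$P$ has three guard sets $G_1,G_2,G_3$ with $|G_1|+|G_2|+|G_3|\le n+h$. In particular, $\lfloor (n+h)/3\rfloor$ vertex guards suffice.*

**Method.** Our argument has some resemblance to the one that Győri and Mezei [5] used for mobile guards in simple orthogonal polygons. They prove a partition theorem for pieces that one guard can cover. They allow cuts more general than straight chords, provided the cuts respect the guard budget, and they use a dual graph to find such a cut.

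Our basic cut deletes a triangle and distributes its area between its two neighbours. It is related to the channels of [2] and the triangle deletion of [1]. We show that in an extremal partition every component of the dual graph has at most one cycle (Sections 2–4). We then colour these components by extending Fisk's argument (Section 5). The count in Section 4 is inspired by Hertel and Mehlhorn's charging of diagonals to reflex vertices [7].

## 2. Plans

### Conventions

We may assume that no three vertices are collinear. Otherwise, approximate $P$ by such polygons and pass to a subsequence on which the three guard sets have the same vertex indices. Segments of sight converge to segments in $P$. So these sets guard the interior of $P$, and hence its closure.

At each vertex $v$, fix a ray $\rho_v$ that splits the interior angle into two angles smaller than $\pi$, and whose line contains no other vertex. For a polygon $X\subseteq P$ with $v$ on its boundary, let $\angle_vX$ be its angle at $v$. We say that $X$ is *pierced at $v$* if $\rho_v$ starts into the interior of $X$.

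Let $X,Y\subseteq P$ be non-overlapping convex polygons whose boundaries both contain a segment $uv$ joining two vertices of $P$. We use two elementary facts throughout.

- **(A)** If neither polygon is pierced at $v$, then $\angle_vX+\angle_vY<\pi$.
- **(B)** If the angle sums at $u$ and at $v$ are both at most $\pi$, then $X\cup Y$ is convex.

### Families of triangles

Let $F$ be a family of non-overlapping triangles in $P$, each spanned by three vertices of $P$. A side is *shared* if it belongs to two triangles of $F$, and *free* otherwise. The *dual graph* has the triangles as nodes and the shared sides as edges. A *component* of $F$ means a component of this graph.

A triangle is a *leaf* if its degree is at most 1, a *link* if its degree is 2, and a *junction* if its degree is 3. For a link $abc$ we always write $ab$ for the free side. We call $ab$ its *base*, $c$ its *apex*, and $ac,bc$ its *legs*.

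Let $e(F)$ be the number of shared sides. Let $g(F)$ be the number of connected components of the union of the closed triangles, so that a common vertex counts as a connection. Our budget is
$$w(F)=2|F|-e(F)+g(F).$$

**Lemma 2.** *A triangulation of $P$ has $w=n+h$. Flipping the diagonal of a convex quadrilateral formed by two triangles preserves $w$. Deleting a leaf or a link does not increase $w$.*

*Proof.* A triangulation has $|F|=n+2h-2$, $e=n+3h-3$ and $g=1$. A flip changes none of the three terms. Deleting a triangle of degree $\delta\le2$ lowers $2|F|-e$ by $2-\delta$ and raises $g$ by at most $2-\delta$. In particular, for $\delta=2$ the two neighbours meet at the apex and together contain all three vertices. ∎

### Rooms

Suppose $P$ is partitioned into convex polygons $R(T)\supseteq T$, one for each $T\in F$. We call them *rooms*. Their corners need not be vertices of $P$. Each vertex of $T$ sees all of $R(T)$.

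The line through a shared side separates the two corresponding rooms. Hence a junction equals its room, and a link has the same angle at its apex as its room.

A link $T=abc$ is *bare* if $R(T)=T$. Turn about $b$ inside the interior angle of $P$, starting from $bc$ and moving towards and then past $ba$. If this turn meets $\rho_b$, and $R(T)$ is not pierced at $b$, then $T$ is *anchored at $b$*. In that case no polygon adjoining $T$ across $bc$ is pierced at $b$ either. Anchoring at $a$ is defined symmetrically.

The link is *legal* if it is bare, or if both of the following hold:

- it is anchored at $a$ or at $b$;
- if it is pierced at $c$, then each $u\in\{a,b\}$ at which it is not anchored satisfies
$$\angle_uR(T)+\angle_cR(T)\le\pi. \tag{1}$$

A **plan** is a family $F$ with such a partition into rooms, in which $w(F)\le n+h$ and every link is legal. Every triangulation of $P$ is a plan.

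A triangle that loses a neighbour and keeps its room becomes a leaf or a bare link. It therefore needs no check of legality.

### Dissolving a link

Let $T=abc$ be a link. If it is pierced at $c$, cut $R(T)$ along $\rho_c$ into convex parts $R_a\supset ac$ and $R_b\supset bc$. Otherwise one leg, say $bc$, lies between the other leg and $\rho_c$ in the interior angle of $P$. In that case put $R_a=R(T)$ and $R_b=\emptyset$.

Let $u\in\{a,b\}$, and let $Y\subseteq P$ be a convex polygon adjoining $T$ across $uc$. If $R_u\neq\emptyset$, then neither $R_u$ nor $Y$ is pierced at $c$. So (A) and (B) give
$$\angle_uR(T)+\angle_uY\le\pi\quad\Longrightarrow\quad Y\cup R_u\text{ is convex}. \tag{2}$$

Let $T_u$ be the neighbour of $T$ across $uc$. To *dissolve* $T$ is to delete it and add $R_u$ to $R(T_u)$ for $u=a,b$.

**Lemma 3.** *Consider a plan, except that the link $T=abc$ need not be legal. Suppose that $\angle_uR(T)+\angle_uR(T_u)\le\pi$ for $u=a,b$. Suppose also that whenever $T_u=ucd$ is a junction, one of the following holds:*

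- **(D1)** *$T_u$ is not pierced at $d$;*
- **(D2)** *$T$ is anchored at $u$;*
- **(D3)** *$T$ is bare, and $d$ is at least as far from the line $ab$ as $c$ is.*

*Then dissolving $T$ gives a plan.*

*Proof.* The new rooms are convex by (2), and $w$ does not increase. The two legs can be checked independently, so take $u=a$. We need only consider a junction $T_a=acd$ that receives a nonempty $R_a$. It becomes a link with base $ac$ and apex $d$, anchored at $c$.

Under (D1) it is legal. Under (D2) it is also anchored at $a$, so it is legal.

Under (D3), its room has angles $\angle dab$ at $a$ and $\angle adc$ at $d$. The point $c$ lies in the strip between the line $ab$ and its parallel through $d$. Hence $\angle adc\le\pi-\angle dab$, which is (1). ∎

## 3. An extremal plan

A *pair* consists of a bare link $abc$ and a junction $bcx$ whose union $abxc$ is convex and is not pierced at $c$. Its *height* is the distance from $x$ to the line $ab$.

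Choose a plan together with a family of disjoint pairs, by the following criteria in order:

- **(E1)** minimize $|F|$;
- **(E2)** minimize the total area of the triangles that are leaves or links;
- **(E3)** maximize the number of pairs;
- **(E4)** minimize the sum of their heights.

These quantities take finitely many values, so the choice is possible. We fix it from now on.

The union $abxc$ of a chosen pair is a *quad*. It has *base* $ab$, *legs* $ac,bx$, and *top* $cx$. We always use this lettering. Flipping a quad gives a bare link $abx$ and a junction $acx$, and hence another plan of the same size.

The polygon $P$ is now divided into *pieces* of three kinds:

- the quads;
- the *singles*, which are the rooms of the leaves and of the unpaired links;
- the *cores*, which are the components, under sharing of sides, of the set of unpaired junctions.

Quads and singles are convex, and together they are called *cells*. The *corners* of a cell are the vertices of its triangles. A *seam* is a side shared by triangles of different pieces.

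We regard a core as the surface obtained by gluing its triangles along shared sides only. Thus distinct *corners* of a core may lie at the same vertex of $P$. Every boundary side of a core is a seam with a cell.

A *triangle in a core* is any triangle lying in it and spanned by three of its corners. Non-overlapping triangles in a core extend to a triangulation of that core. Retriangulating a core preserves $w$ and all of (E1)–(E4).

We also use the following operation.

**(Q)** If a second side of a quad becomes free, triangulate the quad so that each of its two triangles has a free side, and delete one of them. The other is then a leaf, so its room is only required to be convex.

**Lemma 4.**

*(a) The union of two cells sharing a seam is not convex.*

*(b) Let a bare link $abc$ and a junction $acd$ have angle sum at most $\pi$ at $a$. Then $d$ is at least as far from the line $ab$ as $c$ is. This remains true after retriangulating cores.*

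*Proof.* (a) Suppose the union is convex. Delete the triangles of the first cell, starting with the link if it is a quad. If the second cell is a single, its triangle is now a leaf. If it is a quad, reduce it to a leaf by (Q). Give this leaf the union as its room. This contradicts (E1).

(b) Otherwise $a,b,d$ lie strictly on one side of the parallel to $ab$ through $c$, so $abcd$ is convex. Flipping gives a junction $bcd$ and a bare link $abd$ of smaller area than $abc$. This contradicts (E2). ∎

### Blocked legs

Let $s=uv$ be a leg of a cell $X$, where $X$ is a quad or the room of an unpaired link. The endpoint $u$ on the base is the *foot* of $s$. The *body* $B$ of $s$ is $X$ itself if $X$ is a single. If $X$ is a quad, $B$ is the triangle spanned by the base and $s$.

The *partners* of $s$ depend on the piece on the other side of $s$:

| Piece across $s$ | Partners of $s$ |
|---|---|
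| a single | that single |
| a quad with $s$ as a leg | the body of $s$ in that quad |
| a quad with $s$ as its top | the whole quad |
| a core | all triangles in that core with side $s$ |

The leg $s$ of $X$ is *blocked* if $\angle_uB+\angle_uY>\pi$ for every partner $Y$. By (A), a leg of a link anchored at the foot of that leg is not blocked.

Any partner can be made *present*, meaning that it is a room or a quad of the plan, by flipping a quad or retriangulating a core. For a link, this can be done for one partner of each leg simultaneously. Indeed, the two partners occupy disjoint angles at the apex, so they do not overlap. They also cannot come from the same convex quad.

**Lemma 5.** *Every unpaired bare link has a blocked leg. Both legs of every quad are blocked.*

*Proof.* In each case we suppose otherwise and dissolve a link, contradicting (E1). For each unblocked leg under consideration, choose a partner with angle sum at most $\pi$ at the foot, and make it present.

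If the partner is a single or a body in a quad, its triangle is not a junction, so Lemma 3 asks nothing more. If it is a whole quad, add $R_u$ to that quad using (2), and apply (Q). So it remains to verify one of (D1)–(D3) for each receiving junction.

*An unpaired bare link has no blocked leg.* Dissolve it. Partners in cores satisfy (D3) by Lemma 4(b).

*The leg $ac$ of a quad is not blocked.* Dissolve $abc$. The angle condition across $bc$ holds because the quad is convex. By Lemma 4(b), condition (D3) holds for $bcx$ and for a partner in a core.

*The leg $bx$ of a quad is not blocked.* Suppose first that the chosen partner is a triangle $bxr$ in a core. We claim that $r$ is at least as far from the line $ab$ as $x$ is.

Suppose $r$ is closer. By Lemma 4(b), $c$ is no farther from that line than $x$. So $bcx\cup bxr$ is convex at $x$. It is convex at $b$ because $\angle abx+\angle xbr\le\pi$. Flip it into the junctions $bcr$ and $cxr$. Then $abc$ and $bcr$ form a pair, since their union is convex at $b$ and its angle at $c$ is contained in that of the old quad. This pair has smaller height, contradicting (E4). The claim follows.

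Now, whatever the partner is, flip the quad and dissolve $abx$. The junction $acx$ satisfies (D1), since the quad is not pierced at $c$. A partner in a core satisfies (D3) by the claim. ∎

## 4. Every component has at most one cycle

Let $C$ be a component with at least two triangles, and let $m$ be its number of cells.

### Tokens

A *fan* is a maximal sequence of triangles around a vertex $v$ in which consecutive triangles share a side at $v$. Since $v\in\partial P$, every fan has two ends, each on a free side. So the number of fans equals the number of free sides.

If $C$ has $\ell$ leaves and $p$ links, it has $2\ell+p$ fans. Exactly $\ell$ of them consist of one triangle, namely those at the tips of the leaves. Each cell contains exactly one leaf or link. Hence exactly $\ell+p=m$ fans have two or more triangles.

Place a *token* on every pierced corner of a piece of $C$, except at the tips of leaves. For each non-bare link, also choose one vertex at which it is anchored and place an *anchor token* there.

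A fan at $v$ carries at most one token. Indeed, $\rho_v$ pierces at most one piece. An anchor token means that $\rho_v$ lies beyond that particular end of the fan and pierces none of the fan's rooms. Consequently,
$$\text{there are at most } m \text{ tokens.} \tag{3}$$

Tokens on corners of cores stay where they are. A token on a pierced corner of a cell is given to a seam of that cell at that corner, as follows.

1. If the cell has only one seam at the corner, that seam receives the token.
2. A token at the corner $x$ of a quad goes to the top. Recall that the corner $c$ is not pierced.
3. If the corner is the apex of an unpaired link that has a blocked leg, fix one blocked leg and give the token to the other leg.
4. If the corner is the apex $c$ of an unpaired link with no blocked leg, the link is not bare, by Lemma 5. Let its anchor token be at $b$. Give the apex token to $ac$ and the anchor token to $bc$.

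All other anchor tokens are *unused*. A seam *owns* an endpoint if it has received a token there. The rules have the following consequence.

**(†)** *Suppose a seam $s=uv$ owns nothing, and a cell $X$ at $s$ is pierced at $v$. Then $s$ is a blocked leg of $X$ with foot $u$, the cell $X$ is not pierced at $u$, and the body of $s$ satisfies $\angle_uB+\angle_vB\le\pi$.*

The first two assertions follow from the rules and Lemma 5. The inequality is clear for a quad or a bare link. A non-bare link is not anchored at the foot of a blocked leg, so for it the inequality is (1).

**Lemma 6.**

*(a) Every seam between two cells owns an endpoint.*

*Now let $s$ be a seam between a cell $X$ and a core $Z$, and suppose that $s$ owns nothing.*

*(b) Every triangle $J$ in $Z$ with side $s$ is pierced at an endpoint of $s$.*

*(c) Let $t$ be an interior point of $Z$ such that $\Delta=\operatorname{conv}(s\cup\{t\})$ lies in $Z$ and is pierced at neither endpoint of $s$. If $X$ is pierced at neither endpoint of $s$, then $X\cup\Delta$ is convex. Otherwise $B\cup\Delta$ is convex, where $B$ is the body of $s$ in $X$.*

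*Proof.* (a) Suppose the seam $s=uv$ between cells $X$ and $X'$ owns nothing. By Lemma 4(a), one of the cells is pierced at an endpoint of $s$, say $X$ at $v$. By (†), $s$ is a blocked leg of $X$ with foot $u$, and $X$ is not pierced at $u$. By (A), $X'$ is then pierced at $u$. By (†) again, $s$ is a blocked leg of $X'$ with foot $v$.

The two bodies of $s$ are each other's partners. So their four angles along $s$ sum to more than $2\pi$. This contradicts the inequality in (†).

(b) Suppose $J$ is pierced at neither endpoint, and make it present. If $X$ were pierced at an endpoint of $s$, then by (†) $s$ would be a blocked leg at whose foot neither $X$ nor $J$ is pierced. This contradicts (A). So $U=X\cup J$ is convex and is pierced at neither endpoint of $s$. We go through the possibilities for $X$.

*The room of a leaf.* Flip $s$. Each of the two new triangles has a free side. Delete one, and give the room $U$ to the other, which is now a leaf. This contradicts (E1).

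*A bare link.* It forms a new pair with $J$, contradicting (E3).

*The room of a non-bare link $abc$, anchored at $b$.* Let $x$ be the third vertex of $J$. Both of the following subcases contradict (E1).

- If $s=ac$, flip $s$ to obtain $abx$ and $bcx$. Delete $abx$ and give $bcx$ the room $U$. This link is anchored at $b$ and is not pierced at its apex $c$, so it is legal.
- If $s=bc$, flip $s$ to obtain the link $abx$ and the junction $acx$. Give $abx$ the part of $U$ outside $acx$, which is convex. This link is anchored at $b$. Dissolve it by Lemma 3. Across $ax$, use the convexity of $U$ and (D1). Across $bx$, use (A) and (D2).

*A quad $abxc$.* Its legs are blocked, so by (A) the seam $s$ is its top. Write $J=cxz$. Retriangulate the convex pentagon $U$, by flips, into $acz$, $abz$ and $bxz$. Dissolve $abz$. Both receiving junctions satisfy (D1), since $U$ is not pierced at $c$ or $x$. This contradicts (E1).

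(c) The first statement follows from (A) and (B). For the second, use the notation of (†). The angle sum of $B$ and $\Delta$ at $u$ is less than $\pi$ by (A). Suppose that $\angle_vB+\angle_v\Delta>\pi$.

Since $X$ is pierced at $v$, the corner $v$ of $Z$ is not pierced, so its angle is less than $\pi$. Let $u,v,y$ be consecutive corners of $Z$. Sweep a segment from $u$ to a point moving from $v$ to $y$, until the segment first meets another corner. That corner spans with $s$ a triangle $J$ in $Z$, and
$$\angle_uJ\le\angle vuy<\pi-\angle_vZ\le\pi-\angle_v\Delta<\angle_vB\le\pi-\angle_uB .$$
This is impossible because $s$ is blocked. So (B) applies to $B$ and $\Delta$. ∎

### The structure of cores

A corner of a core is *idle* if it is neither pierced nor owned by one of the two boundary sides of the core at that corner. Since a fan has at most one token, an owned corner is not pierced and has only one owner. Every unpierced corner has angle less than $\pi$.

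We use standard facts about shortest paths in a simple polygon [9]. They hold equally in the universal cover of a triangulated polygonal surface with no interior vertices [6].

- Shortest paths are unique and bend only at corners. Locally shortest paths are shortest.
- Let $vv'$ be a boundary side and $t$ a point not on it. Suppose that neither of the shortest paths from $v$ and $v'$ to $t$ passes through the other endpoint. Then $vv'$ and the two paths, up to their first common point, bound a simple polygon called the *funnel*. Its vertices are corners or $t$.

**Lemma 7.** *Every core $Z$ is simply connected and has at most one idle corner. If it has an idle corner, then every interior point $t$ of $Z$ that lies on none of the rays $\rho_v$ satisfies the hypothesis of Lemma 6(c) for some boundary side $s$ of $Z$ that owns nothing.*

*Proof.* Work in the universal cover $\tilde Z$, with its boundary oriented. Fix a target $t$, which is either a corner or an interior point on none of the rays. Classify the corners $v\ne t$ as follows.

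- A pierced corner is *forward* if the shortest path to $t$ leaves it between $\rho_v$ and the outgoing side, that side included. Otherwise it is *backward*.
- A corner owned by its incoming side is forward. A corner owned by its outgoing side is backward.
- An idle corner is both forward and backward.

**Claim.** *Suppose a boundary side $s$ leads from a forward corner $v$ to a backward corner $v'$. Then $s$ owns nothing, $t$ is not a corner, and $s$ and $t$ span a triangle in $\tilde Z$ that is pierced at neither $v$ nor $v'$.*

By the classification, $s$ owns neither endpoint. At each of $v$ and $v'$, the angle between $s$ and the shortest path to $t$ is unpierced and smaller than $\pi$. Hence the path from $v$ does not pass through $v'$, since it could be shortened there. The same holds with $v$ and $v'$ exchanged.

Triangulate the funnel and take the triangle on $s$. It is pierced at neither $v$ nor $v'$. By Lemma 6(b), applied to its projection to $Z$, its third vertex is not a corner. So that vertex is $t$, and the claim is proved.

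*Simple connectivity.* Suppose $Z$ is not simply connected. Let $\gamma$ be a shortest non-contractible closed curve in $Z$. As a closed curve in the plane, it bends at some corner $v$, where its angle measured inside $Z$ exceeds $\pi$. So $v$ is pierced, and $\rho_v$ lies strictly between the two segments of $\gamma$ at $v$.

Lift to $\tilde Z$, and let $L$ be the boundary line through $v$. Follow $\rho_v$ until it hits the boundary. This gives a chord $\sigma$ ending in the interior of a side $s'$.

The lift of $\gamma$ is an infinite shortest path that meets $\sigma$ only at $v$, and it has one half on each side of $\sigma$. So neither side of $\sigma$ is compact. Therefore $s'$ does not lie on $L$.

Let $v_1$ be the next lift of the same corner along $L$, and let $\sigma_1$ be the corresponding lift of the chord. It is disjoint from $\sigma$ and does not end on $s'$. Hence one endpoint $t$ of $s'$ lies in the region between $\sigma$ and $\sigma_1$.

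For this target, $v$ is forward and $v_1$ is backward. So some side of $L$ between them leads from a forward corner to a backward corner. Since $t$ is a corner, this contradicts the claim. Thus $Z=\tilde Z$ is a disk.

*Idle corners.* If there are two idle corners, take a third corner as $t$. The oriented boundary arc that joins the two idle corners and avoids $t$ starts at a forward corner and ends at a backward one. This again contradicts the claim.

If there is one idle corner, take $t$ as in the statement, and go once around the boundary from that corner back to itself. Some side leads from a forward corner to a backward one, and the claim finishes the proof. ∎

We can now state the partition theorem behind Theorem 1.

**Proposition 8.** *In the chosen plan, every component $C$ of the dual graph has at most one cycle. If it has a cycle, then every core of $C$ has an idle corner, and no non-bare link of $C$ has a blocked leg.*

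*Proof.* We may assume $|C|\ge2$. Let $C$ have $m$ cells, $z$ cores and $E$ seams. Let $z_0$ be the number of cores with no idle corner, and let $k_0$ be the number of unused anchor tokens.

Each seam between two cells accounts for a token, by Lemma 6(a). A core with $k$ boundary sides accounts for one token at each non-idle corner. By Lemma 7, that is $k-1$ tokens if it has an idle corner, and $k$ otherwise. All these tokens are distinct, so (3) gives
$$E-z+z_0+k_0\le m .$$

The dual graph of each piece is a tree; for cores this is Lemma 7. So the cycle rank of $C$ is
$$E-(m+z)+1\le 1-z_0-k_0 .$$

Thus $C$ has at most one cycle, and if it has one then $z_0=k_0=0$. An anchor token is used only under rule 4, where the link has no blocked leg. ∎

## 5. Colouring

A *labelling* of a component $C$ gives each vertex of its triangles a nonempty subset of $\{1,2,3\}$, so that every point in the rooms of $C$ sees a vertex of each colour. Its *cost* is the sum of the sizes of these subsets.

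**Lemma 9.** *Every component $C$ has a labelling of cost at most $2|C|-e(C)+1$.*

*Proof.* We colour fans, and give each vertex the colours of its fans. If all three colours occur on the vertices of a triangle, then every point of its room sees all three colours.

Suppose $C$ is a tree. Gluing its triangles along shared sides gives a triangulated disk whose vertices are the $|C|+2$ fans. It has a proper 3-colouring, unique up to renaming the colours [4]. This has the required cost.

By Proposition 8, we may now assume that $C$ has exactly one cycle. Then $C$ has $|C|$ fans, and the allowed cost is $|C|+1$. Retriangulating pieces changes neither these numbers nor the seams used by the cycle.

**Step 1: removable links.** Suppose that, possibly after retriangulating pieces, the cycle contains a link such that each point of its room is seen by all three vertices of some other triangle of $C$. Delete this link and colour the remaining tree. The cost is at most $|C|+1$, so we are done. This happens in each of the following situations.

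- *The cycle passes through a quad.* It then uses a leg of the quad. Make the body of that leg present. It is a link on the cycle, and it is seen by the vertices of the other triangle of the quad.
- *The cycle contains a non-bare link.* By Proposition 8, neither of its legs is blocked. Make suitable partners present and apply (2).
- *A bare link on the cycle forms a convex quadrilateral with a neighbouring triangle.*

So assume that none of these occurs. The cycle then passes only through cores and unpaired bare links. It contains a link, because cores have acyclic dual graphs and no two cores are adjacent.

**Step 2: cores are seen from outside.** Triangulate every quad $abxc$ of $C$ by the diagonal $ax$. The only leg of a quad to which (†) can apply is $bx$, and its body is now present.

By Proposition 8, every core $Z$ of $C$ has an idle corner. By Lemmas 7 and 6(c), each point of a dense subset of $Z$ is seen by all three vertices of some triangle of $C$ outside $Z$. Taking closures, this holds for every point of $Z$. Hence the triangles of cores need not receive all three colours.

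**Step 3: types.** Let $T=abc$ be a triangle on the cycle, where the cycle uses the sides $ca$ and $cb$. Call $c$ its *pivot*. Delete $T$ and the tree attached at $ab$, if there is one. The fan at $c$ splits into a fan $c'$ on the side $ca$ and a fan $c''$ on the side $cb$.

Colour the remaining tree so that $(c',a)$ has colours $(1,2)$. The colour pair of $(c'',b)$ is the *type* of $T$. There are six types, and each has a colouring of cost at most $|C|+1$ under the conditions stated.

- **Types $(1,3)$, $(2,3)$, $(3,1)$.** All three colours occur on $T$. Since $a$ and $b$ differ, the colouring extends to the attached tree.
- **Type $(1,2)$.** The fans $c'$ and $c''$ agree, which saves one unit. Spend it by adding colour 3 to $a$. Colour the attached tree starting from the colours $(3,2)$ on $(a,b)$.
- **Type $(3,2)$.** All three colours occur on $T$. If $T$ is a link, there is no attached tree, and we have a labelling.
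- **Type $(2,1)$.** The colouring extends to the attached tree. If $T$ lies in a core, we have a labelling by Step 2.

We may therefore assume that *every link on the cycle has type $(2,1)$, and every junction on the cycle has type $(3,2)$*. Neither of these two types changes when $a$ and $b$ are exchanged.

**Step 4: larger cores.** Suppose the cycle passes through a core $Z$ with $k\ge4$ sides, entering through $s$ and leaving through $s'$. Fix a link $T$ on the cycle. By Step 2, for the purpose of colouring we may replace the triangulation of the disk $Z$ by any combinatorial triangulation of a $k$-gon.

Choose corners $p,q,r,y$ in cyclic order, in one of the two directions, such that $s=pq$ and $r$ is an endpoint of $s'$. A triangulation containing $pqr$ gives $p$ and $r$ different colours. A triangulation containing $pqy$ and $qry$ gives them the same colour.

So the same colours on $s$ lead to different colours on $s'$ in the two triangulations, and hence to different types of $T$. One of these types is not $(2,1)$, and Step 3 gives a labelling.

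**Step 5: the remaining case is impossible.** Now every core on the cycle is a single junction, and both its neighbours on the cycle are links.

We first show that such a junction has the same pivot as each of these neighbours. Let $T=abc$ be a link on the cycle, and let $T'=bcd$ be the next triangle. Cut $C$ along $bc$ only, and colour the resulting tree so that $(c,a,b)$ has colours $(1,2,3)$ in $T$. Since $T$ has type $(2,1)$, the vertices $(c,b,d)$ have colours $(2,1,3)$ in $T'$.

Suppose the pivot of $T'$ is $b$. After deleting $T'$, the two exposed sides $(b,c)$ and $(b,d)$ have colours $(3,1)$ and $(1,3)$. After renaming colours, this is type $(2,1)$. So if $T'$ is a junction, its pivot must be $c$.

Glue the $N$ triangles of the cycle along the $N$ sides used by the cycle. This gives an annulus $A$ with $N$ vertices. Each vertex has angle less than $2\pi$, and the angles sum to $N\pi$.

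Each of the $N$ glued sides is a leg of a bare link. By Step 1, its two triangles have angle sum greater than $\pi$ at one endpoint. Call that endpoint the *head* of the side. It is unique, since the four angles along the side sum to less than $2\pi$.

If two sides have the same head, they belong to a common triangle, since otherwise the angle of $A$ there would exceed $2\pi$. So a vertex is the head of at most two sides. If it is the head of two, it is the pivot of the triangle between them.

That triangle is not a link, because a link has a blocked leg by Lemma 5, and the head of that leg is its foot. So the triangle is a junction $J$.

Both neighbours of $J$ have the same pivot as $J$. Hence each of the other two vertices of $J$ lies on just one glued side of $A$, and the head of that side is the pivot. These two vertices are therefore heads of no side. Each lies in $J$ and one link of $A$ only, so different junctions give different vertices.

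Let $d_i$ be the number of vertices of $A$ that are heads of exactly $i$ sides. We have shown that $d_0\ge2d_2$. There are $N$ sides and $N$ vertices, so $d_0=d_2$. Hence $d_0=0$.

Thus every vertex of $A$ has angle greater than $\pi$. This contradicts the angle sum $N\pi$. ∎

### Proof of Theorem 1

Let the chosen plan $F$ have $\kappa$ components. Label each by Lemma 9. The costs sum to at most $2|F|-e(F)+\kappa$.

Order the components so that all but $g(F)$ of them share a vertex with an earlier component. Go through them in this order. Whenever a component shares a vertex with an earlier one, rename its colours so that one of its colours at that vertex is already present there.

Give each vertex the union of its labels. Each such coincidence saves one unit, so the total cost is at most
$$2|F|-e(F)+\kappa-\bigl(\kappa-g(F)\bigr)=w(F)\le n+h .$$

Let $G_i$ be the set of vertices that have colour $i$. The rooms cover $P$, so each $G_i$ is a guard set, and $|G_1|+|G_2|+|G_3|\le n+h$. The smallest of the three has at most $\lfloor (n+h)/3\rfloor$ vertices. ∎
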